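\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hp}{\mathbb{H}}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{\theenumi}

\begin{document}

\title{Heptagonal Surfaces in the Moduli Space of Large Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Call a hyperbolic surface heptagonal if it covers the $(2,3,7)$ triangle orbifold. We show that every closed hyperbolic surface with systole at least $\epsilon$ is $L$-bi-Lipschitz to a heptagonal surface, where $L$ depends on $\epsilon$ but not on the genus. Thus a single commensurability class of arithmetic surfaces is coarsely dense in the thick parts of all moduli spaces at once. For this orbifold, this gives a positive answer to a question of Fletcher, Kahn and Markovic. We deduce that a hyperbolic surface of any topological type is quasiconformally equivalent to a cover of a closed orbifold if and only if its injectivity radius is bounded below.
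\end{abstract}

\maketitle

\section{Introduction}

\subsection{Heptagonal surfaces}
Fix a closed surface or orbifold $S_0$. How well do its covers fill out moduli space? The covers of a torus are dense in the moduli space of tori. A hyperbolic $S_0$ has only finitely many covers of each genus $g$, and they all lie in a fixed thick part of $\mathcal{M}_g$. By compactness they come within some distance of every point of that thick part. The problem is whether this distance stays bounded as $g\to\infty$.

We solve this problem for the smallest orientable hyperbolic orbifold. Throughout, hyperbolic surfaces are complete, connected and oriented. Such a surface is \emph{$\epsilon$-thick} if every essential closed curve has length at least $\epsilon$. Let $\Delta<\mathrm{PSL}_2(\R)$ be the $(2,3,7)$ triangle group.

\begin{definition}
A hyperbolic surface is \emph{heptagonal} if it is the quotient of $\Hp^2$ by a torsion-free subgroup of $\Delta$.
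\end{definition}

Equivalently, the surface is tiled by regular heptagons, three at each vertex. Dually, it is tiled by equilateral triangles, seven at each vertex. Our main result is the following.

\begin{theorem}\label{main}
For every $\epsilon>0$ there exists $L=L(\epsilon)$ such that every closed $\epsilon$-thick hyperbolic surface admits an orientation preserving $L$-bi-Lipschitz homeomorphism to a heptagonal surface.
\end{theorem}

In particular, for every $g\geq 2$, the Teichm\"uller balls of radius $1+\log L$ about the heptagonal surfaces cover the $\epsilon$-thick part $\mathcal{M}_{g,\epsilon}$. Since $\Delta$ is arithmetic \cite{Tak}, the centers of these balls are mutually commensurable arithmetic surfaces.

\subsection{Approximation by covers and the Ehrenpreis conjecture}
By the Ehrenpreis conjecture, proved by Kahn and Markovic \cite{KM} and made effective by Luo \cite{Luo}, every closed hyperbolic surface has a finite cover which is nearly isometric to a cover of $S_0$. Fletcher, Kahn and Markovic \cite{FKM} asked what remains true if one does not pass to a cover. They showed that near isometry is lost, even for surfaces of large injectivity radius \cite[Theorem 1.8]{FKM}. Their Question 1.7 asks for the next best thing: given a closed surface or orbifold $S_0$ with $|\chi(S_0)|\leq 2$, are there constants $I(S_0)$ and $d(S_0)$ such that each closed surface of injectivity radius above $I(S_0)$ lies within distance $d(S_0)$ of a cover of $S_0$?

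\begin{corollary}
For $S_0=\Hp^2/\Delta$ the answer is yes, and $I(S_0)$ may be any positive number.
\end{corollary}

A spectral argument is presented in \cite{FKM} as a negative answer to this question. In that argument $S_0$ is chosen after the distance. It therefore shows that $d(S_0)$ cannot be independent of $S_0$, and it leaves the question open for each fixed base.

It is proved in \cite{FKM} that $\mathcal{M}_{g,\epsilon}$ needs $g^{2g}$ balls of a fixed radius to cover it, up to exponential factors. The arithmetic surfaces have the same superexponential growth \cite{BGLS}, but counting does not tell us where they are. Surfaces built from Euclidean equilateral triangles, with no constraint on the vertex degrees, are much more flexible. Their distribution in $\mathcal{M}_g$ was studied by Vasudevan \cite{V}, and the non-compact case by Bishop and Rempe \cite{BR}. The difficulty in Theorem \ref{main} is to make every degree exactly seven. A defect in such a triangulation has holonomy around it, which no local change can remove.

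\subsection{Slit tilings}
We prove Theorem \ref{main} by converting it into a system of equations in integers. A \emph{tile} is an oriented polygon with a weight at each corner, of one of four kinds. Three of them are
\[ T_3=(2,2,2),\qquad T_7=(3)^7,\qquad T_{28}=(3,3,3,4)^7, \]
where exponents denote repetition. The fourth tile $E$ is constructed in Lemma \ref{patches}. It has $44$ corners, one of weight $0$ and the others of weights $2$, $3$ or $4$.

Let $X$ be a closed hyperbolic surface. Take finitely many disjoint oriented compact arcs in $X$, called \emph{slits}, and let $\widehat X$ be $X$ cut open along them. Each slit gives a boundary circle of $\widehat X$, made of a left and a right \emph{bank}.

\begin{definition}
A \emph{slit tiling} of $X$ consists of a family of slits and of disjoint properly embedded arcs in $\widehat X$, called \emph{doors}, which cut $\widehat X$ into discs. Each disc is identified with a tile, preserving orientation, so that doors correspond to edges and arcs of $\partial\widehat X$ to corners. We require that each endpoint of a slit is interior to a corner of weight $0$, and that each such corner contains exactly one endpoint.
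\end{definition}

The \emph{discrepancy} of a subarc of a slit is the total weight of the corners contained in its left bank, minus that for its right bank. The tiling is \emph{balanced} if every whole slit has discrepancy zero. It is \emph{$C$-bounded} if
\begin{itemize}
\item the slits and doors lie in the $1$-skeleton of a triangulation with degrees at most $C$ and at most $C$ triangles in each tile, whose equilateral metric is $C$-bi-Lipschitz to $X$;
\item every subarc of a slit has discrepancy at most $C$ in absolute value.
\end{itemize}
There is no bound on the lengths of the slits.

\begin{theorem}\label{zip}
If $X$ has a balanced $C$-bounded slit tiling, then $X$ is $L$-bi-Lipschitz to a heptagonal surface, where $L$ depends only on $C$.
\end{theorem}

\begin{theorem}\label{exist}
For every $\epsilon>0$ there exist $C$ and $g_0$ such that every closed $\epsilon$-thick surface of genus at least $g_0$ has a balanced $C$-bounded slit tiling.
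\end{theorem}

A local change of the tiling alters the discrepancies of several slits at once. Controlling all subarcs therefore resembles the discrepancy problem for several permutations, where a logarithmic loss is unavoidable in general \cite{NNN}. We avoid this loss by designing the slits in generations. Each slit is balanced exactly, at the expense of errors of mean zero on a later generation, and the rounding method of Beck and Fiala \cite{BF} keeps these errors bounded. The cascade is similar in spirit to Spielman's codes \cite{Sp}. It stops at slits which return to one place often enough to correct themselves.

\subsection{Proof of Theorem \ref{main}}
For $g\geq g_0$, combine Theorems \ref{exist} and \ref{zip}. The homeomorphism constructed there preserves orientation. For the finitely many remaining $g$, the space $\mathcal{M}_{g,\epsilon}$ is compact by Mumford's theorem, and heptagonal surfaces exist in every genus $g\geq2$ by \cite{EEK}. So it suffices to enlarge $L$. \qed

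\subsection{Application of Theorem \ref{main}: surfaces of infinite type}
Since $L$ does not depend on the genus, we can pass to limits.

\begin{theorem}
Every $\epsilon$-thick hyperbolic surface, closed or not, is $L(\epsilon)$-bi-Lipschitz to a heptagonal surface. Consequently, the following are equivalent for a hyperbolic surface $X$:
\begin{enumerate}
\item the injectivity radius of $X$ is bounded below;
\item $X$ is quasiconformally equivalent to a heptagonal surface;
\item $X$ is quasiconformally equivalent to a cover of a closed hyperbolic orbifold.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $X=\Hp^2/H$ be $\epsilon$-thick, and write $H$ as an increasing union of finitely generated subgroups $H_n$. Each $H_n$ is convex cocompact, so it lies in a cocompact torsion-free Fuchsian group $G_n$ (double the convex core; the elementary cases are clear). Only finitely many non-trivial conjugacy classes of $G_n$ have length less than $\epsilon$, and none of them meets $H_n$.

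Ribes and Zalesskii \cite{RZ} proved that if an element of a limit group, such as $G_n$, has no conjugate in a given finitely generated subgroup, then the same is true in some finite quotient. Choose one finite quotient which works for all the short classes. The preimage of the image of $H_n$ is then the group of a closed $\epsilon$-thick surface.

Theorem \ref{main} now gives $L$-bi-Lipschitz maps $f_n:\Hp^2\to\Hp^2$ with $f_nH_nf_n^{-1}\subset\Delta$. After composing with elements of the cocompact group $\Delta$, a subsequence converges to an $L$-bi-Lipschitz homeomorphism $f$. Since $\Delta$ is discrete, $fHf^{-1}\subset\Delta$. This proves the first claim, and so (i) implies (ii). Clearly (ii) implies (iii). Finally, (iii) implies (i), because a quasiconformal conjugacy preserves the types of elements and changes translation lengths by a bounded factor.
\end{proof}

\subsection{Other base surfaces}
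Our proof treats only the base $\Hp^2/\Delta$, because the four tiles are special to it. In particular, we do not settle Question 1.7 of \cite{FKM} when $S_0$ is a surface of genus $2$. In that case the length of a boundary curve over a non-separating geodesic carries a non-zero class in $H_1(S_0;\R)$. This prevents the local corrections of Lemmas \ref{mean} and \ref{total}, so a further idea would be needed.

\section{The tiles}

Here we realize the tiles as unions of heptagons and prove Theorem \ref{zip}. We then build the polygons that will be used to adjust discrepancies.

\subsection{Patches of heptagons}
A \emph{patch} is a disc glued from regular heptagons with angles $2\pi/3$, with three heptagons at each interior vertex and one or two at each boundary vertex. Label a boundary vertex $a$ in the first case and $b$ in the second.

\begin{lemma}\label{patches}
Each tile is realized by a patch in the following sense. Some boundary edges of the patch are designated as doors, and the paths between consecutive doors correspond to the corners of the tile. The vertices of a corner of weight $n\geq2$ read $a(ab)^{n-1}aa$, and those of the corner of weight $0$ read $ab$.
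\end{lemma}

\begin{proof}
Record a patch by the cyclic sequence of lengths of its runs of $a$'s. Put a door in the middle of every run of length $4$. Two such doors which are separated only by $n-2$ runs of length $1$ bound a corner of weight $n$.

We use two operations on patches with no two adjacent $b$'s. \emph{Adding a ring} means attaching a heptagon along each boundary path between consecutive $a$'s, and gluing neighboring new heptagons along an edge. This replaces each entry $\rho$ by $2,3^{\rho-1}$. \emph{Filling a notch} means attaching one heptagon along the two edges at a $b$. This replaces the adjacent entries $\rho,\rho'$ by $\rho-1,4,\rho'-1$. Filling all the notches inside a \emph{block} $2,3^j,2$ turns it into $1,(4,1)^{j+1}$.

Three heptagons about a vertex give $(4,4,4)$, which realizes $T_3$. A heptagon with its seven neighbors gives $(3)^7$, and filling every notch gives $(1,4)^7$, which realizes $T_7$. Adding a ring to this patch gives $(2,3,3,3,2)^7$. Filling these seven blocks realizes $T_{28}$.

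To construct $E$, start from a chain of three heptagons, with sequence $(5,1,5,2)$. Add a ring and fill the two blocks $2,3^4,2$:
\[ (5,1,5,2)\ \longrightarrow\ (2,3^4,2,\ 2,3^4,2,\ 3)\ \longrightarrow\ (1,(4,1)^5,\ 1,(4,1)^5,\ 3). \]
There are now eleven entries larger than $1$. They are separated by single $1$'s, except for one occurrence of $4,1,1,4$. Add another ring. The resulting sequence is a concatenation of nine blocks $2,3^3,2$, one block $2,3^2,2$, one block $2,2$, and the word $2,3,3,3$. Fill the blocks, and fill the first two notches of the last word, which becomes $1,4,1,4,2,3$.

The final sequence consists of $42$ entries $4$, some entries $1$, and a single pair $2,3$. In this pair we put two more doors, as in $aa|ba|aa$. The mirror image of this patch has the required form, and it defines $E$.
\end{proof}

\subsection{Proof of Theorem \ref{zip}}
Replace each tile by its patch, and glue along the doors to get a surface $\widehat Y$ homeomorphic to $\widehat X$. Consider the boundary circle coming from one slit. At the end of a door, two $a$'s merge into a $b$. The exceptions are the two vertices labeled $b$ in the corners of weight $0$, which now lie in three heptagons. These two vertices divide the circle into two arcs. The arc which corresponds to a bank of total weight $m$ has $2m+1$ edges, and its interior vertices read $(ab)^m$.

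Since the tiling is balanced, the two arcs have equal length. Fold one onto the other. This matches each $a$ with a $b$. Doing so for every slit gives a closed surface $Y$ with three heptagons at each vertex.

It remains to control the distortion. All constants below depend only on $C$. The triangulated tiles fall into finitely many types, so there is an orientation preserving homeomorphism $F:\widehat X\to\widehat Y$ which respects tiles and doors and is uniformly bi-Lipschitz for the path metrics.

We define a map $F':\partial\widehat X\to\partial\widehat Y$ which commutes with the foldings. On a left bank take $F$, adjusted in a uniformly bi-Lipschitz way near the endpoints so that these go to the two folding vertices. On the right bank $F'$ is then determined. Let $x$ and $x'$ be the two copies of a point of a slit. The distances of $F(x)$ and $F(x')$ from the first folding vertex, measured along $\partial \widehat Y$, differ by twice the discrepancy of a subarc plus a bounded error. Hence $\theta=F'\circ F^{-1}$ is uniformly bi-Lipschitz, and its lift to the universal cover of each boundary circle has bounded displacement.

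The boundary circles have disjoint collars which are uniformly bi-Lipschitz to products with $[0,1]$. Extend $\theta$ over them by
\[ (s,t)\mapsto\big((1-t)\theta(s)+ts,\ t\big), \]
and by the identity elsewhere. This extension is uniformly bi-Lipschitz, and its composition with $F$ descends to the required map $X\to Y$. \qed

\subsection{Adjustable polygons}
A \emph{tiling} of an abstract polygon is a dissection by diagonals into tiles. The weight of a corner is the sum of the weights of the tile corners in it. The tilings in the next two lemmas do not use $E$.

\begin{lemma}\label{mean}
There are a polygon $P$ with a distinguished corner, an integer $c$, and random tilings $\tau_0,\tau_1$ of $P$ with the following properties. The distinguished corner always has weight $c+i$ in $\tau_i$. Every other corner has the same expected weight in $\tau_0$ and in $\tau_1$.
\end{lemma}

\begin{proof}
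Let $V\subset\Z^7$ be the set of weight vectors of tilings of a polygon with seven corners. Flipping a diagonal in a triangulation shows that $2(e_i-e_j+e_k-e_l)$ is a difference of elements of $V$ whenever $i,j,k,l$ are in cyclic order. These vectors span the hyperplane of sum zero. Triangulations have total weight $30$, while $T_7$ has total weight $21$. So the differences span $\R^7$, and there are $y\in\Z^V$ and an integer $q\geq1$ with
\[ \sum_v y_v=0,\qquad \sum_v y_v\,v=qe_1. \]
Let $y'\in\Z^V$ be $1$ at $T_7$, be $-1$ at some triangulation with weight $2$ at the first corner, and vanish elsewhere. Let $m\in\Z^V$ have large positive entries, with sum $n$.

Take $P$ to be a fan of $n$ polygons with seven corners, all sharing their first corner. For $\tau_0$, use the tilings in $V$ with multiplicities $m$, in uniformly random order. For $\tau_1$, do the same with multiplicities $m+y'$ with probability $1-1/q$, and with multiplicities $m+y'+(y-qy')$ with probability $1/q$. In either case the weight of the common corner goes up by exactly $1$. The expected multiplicities are $m+y/q$, so the other expected weights are unchanged.
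\end{proof}

\begin{lemma}\label{total}
There is a polygon $P'$ with two tilings whose total weights differ by $1$.
\end{lemma}

\begin{proof}
A tiling of a polygon with $k$ corners which uses $n_7$ copies of $T_7$, $n_{28}$ copies of $T_{28}$, and otherwise triangles has total weight $6(k-2)-9n_7-65n_{28}$. Take $k$ large, and note that $29\cdot9-4\cdot65=1$.
\end{proof}

Given an integer $B$, we form two larger polygons.
\begin{itemize}
\item The \emph{relay polygon} is a fan about a distinguished corner. It consists of $B$ copies of $P$, then $E$ with its weight $0$ at that corner, then $B$ more copies of $P$. In its \emph{reference state} every copy of $P$ carries $\tau_0$.
\item The \emph{absorbing polygon} is a row of $2B$ copies of $P'$, glued along disjoint edges. In its \emph{reference state} each of the two tilings is used $B$ times.
\end{itemize}
Fix an absolute integer $C_0$ which bounds the total weight of any tiling of $P$ used above, and the weight at any non-distinguished corner of these two polygons. It is important that $C_0$ does not depend on $B$.

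\section{Wiring a ribbon graph}

This section is purely combinatorial, and it produces the long slits.

A \emph{ribbon graph} is an oriented surface made of finitely many discs joined by bands. We allow each disc to have at most one \emph{port}, which is a point of its boundary away from the bands. A \emph{system of wires} is a finite family of disjoint oriented simple arcs which together cross each band at most once. We require that every port is the initial point of a wire, and that all other endpoints are interior to discs. A \emph{strand} is a component of the intersection of a wire with a disc, and every strand must meet the boundary of its disc. A \emph{hub} is a small disc, inside one of the discs, which touches some strands, each at one point, and is otherwise disjoint from the wires.

\begin{theorem}\label{wires}
For every $K\geq3$ there exist $M$ and $N$ with the following property. Every ribbon graph with all degrees at least $M$ carries a system of wires, with a generation in $\{0,1,2,\dots\}$ and a hub assigned to each wire $w$, such that:
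\begin{enumerate}
\item the hubs are disjoint, and no strand touches two of them;
\item the hub of $w$ is either a \emph{relay} or an \emph{absorber}. A relay touches the last strand of $w$ and $K-1$ strands of wires of one generation, which is later than that of $w$. An absorber touches $K$ strands of $w$, all on the same side, and none of them is the first or the last;
\item at most $N$ strands of $w$ touch hubs of other wires.
\end{enumerate}
\end{theorem}

The plan is as follows.
\begin{itemize}
\item We keep a supply of unused vertices of a fixed degree $D$, and give each unfinished wire private access to some of them.
\item Where the unused graph has many parallel edges or loops, we build absorbers.
\item When there are no such places, we end all unfinished wires at relays, and string new wires through the relays. There are so few new wires that they can be given private vertices again.
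\item The unused edges at a used vertex are joined in pairs. Hence the surviving vertices never lose degree, and the constants are the same in every generation.
\end{itemize}

\subsection{States of the construction}
Fix the constants
\[ \mu=2(24K+6)^2+1,\qquad \lambda=(6K+8)\mu,\qquad \delta=\frac{1}{\lambda+1},\qquad q=4(K+1), \]
an odd integer $S\geq6/\delta$, and
\[ \zeta=\frac{\delta}{40(S+1)},\qquad N=\left\lceil\frac{8q}{\zeta\delta}\right\rceil. \]
Finally let $D$ be a large even integer and put $M=2S(D-1)$. In this section $o(\cdot)$ refers to $D\to\infty$ with $K$ fixed, uniformly in the graph.

A \emph{state} consists of the wires and hubs drawn so far, together with an auxiliary graph embedded in their complement. Its vertices are small discs inside the original discs, and its edges are disjoint paths. No band is crossed twice. A \emph{sink} is a path with only one end at a vertex, which comes with a hub touching $K$ of its strands on the same side. A wire that is joined to a sink is thereby finished with an absorber. The vertices are of two kinds.
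\begin{itemize}
\item A \emph{center} has one \emph{open end}, at which an unfinished wire arrives. This is followed in cyclic order by \emph{spokes} numbered $1,\dots,S$. Each spoke is a sink or an edge to a leaf.
\item A \emph{leaf} has exactly $D$ ends. Exactly one of them is a spoke. Each of the others belongs to a sink or to an edge between leaves, possibly a loop.
\end{itemize}
Every unfinished wire arrives at a center. We also allow \emph{dummy} wires, which are treated like the others but are erased at the end, with their hubs.

To \emph{dissolve} an even number of ends on the boundary of a disc is to join them in pairs by disjoint chords. This concatenates the corresponding paths. We discard any resulting closed curve, and any path formed by joining two sinks.

For the initial state, consider an original disc of degree $d\geq M$, and choose $j\in\{1,2\}$ with $j\equiv d \pmod 2$. Starting from the port, if there is one, take $jS$ consecutive groups of $D-1$ band ends, and attach each group to a leaf. Join the leaves, $S$ at a time, to $j$ centers. Dissolve the remaining band ends, whose number is even. If there is a port, draw a wire of generation $0$ from it to the first center. All other open ends are dummies.

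Every later leaf will be one of these initial leaves. So at each leaf, at most one end belongs to an edge that crosses no band.

\subsection{Three reductions}
Each of the following moves turns a state into a state with fewer vertices.

\medskip\noindent\emph{Move 1: a center has a sink as an odd-numbered spoke.} Join the open end to this sink. The spokes on either side of the chord are even in number, and we dissolve them. Then dissolve all the leaves of this center.

\medskip\noindent\emph{Move 2: a leaf has three sinks.} Join its spoke to the middle one, so that the spoke becomes a sink. On each side of this chord, discard a sink if necessary to make the number of ends even, and dissolve them. This move does not use the degree of the leaf.

\medskip\noindent\emph{Move 3: two leaves are joined by $\mu$ edges, or some leaf has fewer than $\delta D$ ends not on loops.} We apply the next lemma, and then Move 2 at the one or two leaves concerned.

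\begin{lemma}
In the situation of Move 3, we can create three sinks at each leaf concerned, keeping its spoke, so that every end at any other leaf still belongs to an edge or a sink.
\end{lemma}

\begin{proof}
Suppose first that $\mu$ edges join two disjoint intervals of ends $I$ and $J$, neither containing a spoke. This includes the case of two leaves. Ignore the edge that crosses no band, if there is one. For at least half of the other edges, the sums of the positions in $I$ and in $J$ have a common parity. By the Erd\H os--Szekeres theorem, $6(4K+1)$ of these occur in the same order in $I$ and $J$, or in opposite orders. Divide them into six consecutive groups.

Write one group as $e_1,f_1,e_2,\dots,f_{2K},e_{2K+1}$. Draw a path which starts from $I$ and runs back and forth along $e_1,\dots,e_{2K+1}$, using chords alternately at $J$ and at $I$. Its $K$ chords at $I$ lie side by side and point in the same direction, so a hub can touch them all on the same side. This is a sink at $I$.

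The numbers of ends strictly between $e_i$ and $e_{i+1}$ in $I$ and in $J$ have the same parity. Delete $f_i$ if they are odd, and dissolve both sets. We treat three of the groups in this way, and the other three with $I$ and $J$ exchanged.

Now suppose that a leaf has fewer than $\delta D$ ends not on loops. Then it has an interval $I_0$ of $\lambda$ consecutive ends of loops. If $2\mu$ of these loops have their other end outside $I_0$, then $\mu$ of them have it on the same side of the spoke, and the first case applies. Otherwise at least $3(K+1)\mu$ loops have both ends in $I_0$. Regard them as subintervals of $I_0$. If $\mu$ of them have a common interior point, the first case applies again. If not, $3(K+1)$ of them are pairwise disjoint. Delete all other loops meeting $I_0$. Chaining together $K+1$ consecutive loops by $K$ chords gives a sink, and we obtain three.
\end{proof}

\subsection{Making a new generation}
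Suppose that there is a center and that no move applies. Call an end of a leaf \emph{usable} if its edge joins two different leaves and crosses a band. A leaf $u$ has $d_u\geq\delta D-4$ usable ends. Put $p_u=d_u/2D$, so that $\delta/3\leq p_u\leq1/2$.

We fix two partitions at each leaf. First, starting from the spoke, divide the usable ends into $q$ consecutive \emph{arcs} whose sizes differ by at most one. Second, number the ends not on loops cyclically; there is an even number of them. Divide them into $S+1$ intervals whose sizes differ by at most one, and divide each interval into its two \emph{parity classes}.

Make the following random choices, independently for each center together with its leaves. The center selects an odd-numbered spoke uniformly. This spoke leads to a leaf, which becomes \emph{active}. Further leaves are made active at random, so that $u$ is active with total probability $p_u$. This is possible because $2/(S+1)\leq p_u$. Each inactive leaf becomes a \emph{collector} or a \emph{spare}, in such a way that every leaf is a collector with probability $\zeta$. It is then a spare with probability at least $1/4$.

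Each active leaf also receives a uniform \emph{rank} in $\{1,\dots,N\}$. Independently, its arcs are labeled periodically as
\[ \text{exit, filler, entrance, filler,}\ \dots, \]
with a uniformly random shift modulo $4$.

Take an arc, or the usable ends in a parity class, or all usable ends at a leaf. Count the edges in this set whose far end has a specified status, rank and label, either plainly or with weight $1/p_v$, where $v$ is the far leaf. The choices at one center affect at most $S\mu$ terms of such a count. By Hoeffding's inequality, the count deviates from its mean by more than $D^{2/3}$ with probability at most $2\exp(-cD^{1/3})$, where $c=c(K)>0$. Each of these events shares random choices with $O(D^2)$ others. By the Lov\'asz local lemma \cite{EL}, we can fix an outcome for which
\begin{equation}\label{conc}
\text{all these counts are within $o(D)$ of their means.}
\end{equation}
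From now on, exits, entrances and fillers are those of active leaves. The \emph{filler graph} has the fillers as vertices, and the edges joining two fillers as edges.

\begin{lemma}\label{match}
We can make the following assignments along usable edges, with no entrance or collector assigned twice. Each exit is assigned an entrance of the next rank or a collector. Each component of the filler graph is assigned a collector.
\end{lemma}

\begin{proof}
By Hall's theorem it suffices to find a fractional assignment. Give weight $2qN/(Dp_up_v)$ to each edge from an exit of $u$ to an entrance of a leaf $v$ of the next rank. By \eqref{conc}, the total weight at an exit of $u$ of rank less than $N$ is
\[ \frac{d_u}{q}\cdot\frac{1}{4N}\cdot\frac{2qN}{Dp_u}+o(1)=1+o(1). \]
The same holds at entrances of rank greater than $1$. Scale the weights by $1-o(1)$, so that all totals are at most $1$. The unmet demand is then $1$ at exits of rank $N$, and $o(1)$ at the other exits.

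By \eqref{conc}, the degrees in the filler graph are at least a constant times $D$. Multiplicities are less than $\mu$, so the components have at least a constant times $D$ vertices. Share the unit demand of a component equally among its fillers, giving each of them $o(1)$.

Now spread the demand of each arc equally over its edges to collectors, of which there are at least $\zeta\delta D/2q$. A collector has at most $D/N$ usable edges to active leaves of rank $N$. Its load is therefore at most
\[ \left(\frac DN+o(D)\right)\frac{2q}{\zeta\delta D}<1. \qedhere \]
\end{proof}

We pass to the next state in four steps.

\medskip\noindent\emph{Step 1: finish the old wires.} At each center, join the open end to the selected spoke, and end the wire just inside the leaf of that spoke. Dissolve the other spokes.

\medskip\noindent\emph{Step 2: draw the new wires.} At an active leaf, Lemma \ref{match} picks one end in every exit and in some of the entrances. Pick a placeholder end in each of the other entrances. List these $2(K+1)$ ends in order from the spoke, and pair them consecutively. Each pair has one entrance and one exit, and we join them by a chord. In the case of a placeholder we draw only the half of the chord at the exit, and the placeholder remains unused.

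These chords and the assigned edges form disjoint paths along which the rank increases. They are the wires of the new generation. Each passes through at most $N$ active leaves and arrives at a collector. If an old wire ends at the leaf, give it a relay which touches its end and all of the $K+1$ chords except the first and the last.

\medskip\noindent\emph{Step 3: dissolve the active leaves.} The wires and the relay divide an active leaf into regions. Every filler lies in one region, and every region contains a filler; this is why two chords were left out of the relay. Mark one filler in each region that has an odd number of unused ends.

If a component of the filler graph has an odd number of marks, turn the edge to its assigned collector into a dummy wire arriving at that collector, and toggle the mark at the filler on this edge. Every component now has an even number of marks. Pair the marks by paths in the filler graph, and delete the edges lying on an odd number of these paths. Every region then has an even number of unused ends, and we dissolve them.

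\medskip\noindent\emph{Step 4: make the new centers.} Consider a collector at which a wire arrives, and delete its loops. The wire arrives in one of its $S+1$ intervals. In each of the others take a parity class, so that the parities alternate around the collector, beginning with that of the wire.

By \eqref{conc}, each such class has at least $\delta D/(10(S+1))=4\zeta D$ usable edges to spares, while each spare has at most $2\zeta D$ usable edges to collectors. By Hall's theorem we can choose one edge from each class, over all these collectors, so that the chosen edges lead to distinct spares. These edges are the new spokes, and these spares are the new leaves. The gaps between consecutive chosen ends at a collector, counting the open end, have even size, and we dissolve them. Finally, dissolve all other collectors and spares.

\medskip
No edge at a spare was deleted or used by a wire. Hence each new leaf still has $D$ ends, and we have a state with fewer vertices.

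\subsection{Proof of Theorem \ref{wires}}
Apply a move whenever one is available, and otherwise make a new generation. The number of vertices decreases, so eventually there are no centers and all wires are finished. Erase the dummies and their hubs.

Properties (ii) and (iii), and the disjointness of the hubs, hold by construction. Between two contacts with hubs, a wire runs along a usable edge or along one of the edges used to build a sink. All of these cross bands, so no strand has two contacts. \qed

\section{Cutting a thick surface into polygons}

We next prepare the ribbon graph to which Theorem \ref{wires} will be applied. From now on, \emph{bounded} allows dependence on $\epsilon$ and on the parameters in the statement at hand, but not on the surface. An \emph{absolute} constant depends on none of these. Put $r=C_0+100$.

We consider decompositions of $X$ into polygons, which may be glued to themselves. Such a decomposition has \emph{bounded geometry} if its edges lie in the $1$-skeleton of a triangulation with bounded degrees and boundedly many triangles in each polygon, whose equilateral metric is boundedly bi-Lipschitz to $X$. Each edge occupies two positions on the boundaries of polygons. We call it \emph{good} if these are in different polygons, or are separated by at least $3r$ corners in both directions.

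\subsection{Large polygons and large degrees}

\begin{lemma}\label{poly}
Let $A\geq30r$ and $A'\geq1$. Every closed $\epsilon$-thick surface of large enough genus has a decomposition with bounded geometry in which all vertices have degree at least $A'$, and each polygon has at most $3A+2$ sides, at least $A/10$ of them good.
\end{lemma}

\begin{proof}
Take a maximal $R$-separated subset of $X$, with $R$ large. Its preimage in $\Hp^2$ is $\epsilon$-separated and $R$-dense. Triangulate the Delaunay cells of the preimage equivariantly by diagonals. The triangles have sides of length at least $\epsilon$ and are inscribed in circles of radius at most $R$. They thus lie in a compact family of non-degenerate triangles, and the resulting triangulation of $X$ has bounded geometry.

The degree of a vertex $v$ is at least the number of sides of its Voronoi polygon, and so is at least $\operatorname{Area}(B_X(v,R/2))/\pi$. For large genus this ball is not all of $X$. It then contains at least $R/2\epsilon-2$ disjoint embedded discs of radius $\epsilon/2$, centered along a minimizing geodesic. We choose $R$ so that all degrees exceed $9AA'$.

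A spanning tree of the dual graph has degrees at most $3$. So it can be divided into subtrees with between $A$ and $3A$ vertices. Each subtree gives a polygon with $n$ sides, where $A+2\leq n\leq3A+2$. If at least $n/10$ of its sides are glued to other polygons, we leave it alone.

Otherwise, perform its $s>9n/20$ self-gluings to get a surface $F$. All vertices of $F$ lie on $\partial F$, since $F$ has at most $9A$ triangle corners. The number $b$ of boundary components is less than $n/10$, so the genus $h$ of $F$ satisfies $2h=s+1-b>n/3$. Cut $F$ into a polygon in a new way, using $2h$ loops at one vertex in the pattern $x_1\cdots x_{2h}x_1^{-1}\cdots x_{2h}^{-1}$, together with $b-1$ further arcs. The new polygon again has $n$ sides, and the edges $x_i$ are good.

There are finitely many possibilities for $F$, so the geometry remains bounded. Each vertex of $F$ accounts for at most $9A$ triangle corners and for at least one new corner. Hence all degrees are at least $A'$.
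\end{proof}

\subsection{Choosing marked positions}
We use Haxell's theorem \cite{Hax}: if the vertices of a graph of maximal degree $k$ are divided into groups of size at least $2k$, then there is an independent set containing one vertex from each group.

\begin{lemma}\label{marks}
There is an absolute constant $G$ with the following property. Given $M$ and $A'$, every closed $\epsilon$-thick surface of large enough genus has a decomposition with bounded geometry and degrees at least $A'$, with some edges marked as \emph{entries} and some corners marked as \emph{ports} or \emph{candidates}, such that:
\begin{enumerate}
\item each polygon has at least $M$ sides on entries, and at most one port;
\item each vertex has exactly one port;
\item among any $4G$ consecutive corners at a vertex there is a candidate;
\item any two marked positions on a polygon are separated by at least $3r$ corners.
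\end{enumerate}
\end{lemma}

\begin{proof}
Let $G\geq 3r$ be a constant to be chosen below. Apply Lemma \ref{poly} with $A=10MG$, increasing $A'$ to at least $G(3A+2)$.

We form groups of three kinds. In each polygon take $M$ disjoint groups of $G$ good sides. Around each vertex divide the corners into consecutive groups of between $G$ and $2G$. Finally, by Hall's theorem, give each vertex $G$ incident polygons of its own, and form a group from one corner at that vertex in each of them.

Consider the disjoint union of all the groups. Join two members if they occupy positions on some polygon which are equal or separated by fewer than $3r$ corners, where a side occupies both positions of its edge. Each corner and each edge appears in at most two groups. So the maximal degree of this graph is at most an absolute constant, independent of $G$. Take $G$ at least twice this constant. Haxell's theorem selects one member of each group, and the three kinds of groups give the entries, the candidates and the ports respectively.
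\end{proof}

\section{Balancing the slits and the proof of Theorem \ref{exist}}

The constants are chosen in the following order. First comes an absolute integer $B$, specified in \eqref{defB}. Next, $K$ is the larger of the numbers of corners of the relay and absorbing polygons. Then $M$ and $N$ are given by Theorem \ref{wires}. Finally we apply Lemma \ref{marks}, with $A'$ a large absolute constant. None of the absolute constants used to define $B$ will depend on $B$, $K$, $M$ or $N$.

\subsection{A rounding lemma}
We need the following form of the Beck--Fiala theorem \cite{BF}; compare \cite{DS}.

\begin{lemma}\label{round}
Let $V_1,\dots,V_n\subset\R^k$ be finite sets of vectors of $\ell^1$ norm at most $\kappa$, and let $x_j$ lie in the convex hull of $V_j$. Then there are $v_j\in V_j$ with $\|\sum_j(v_j-x_j)\|_\infty\leq2\kappa$.
\end{lemma}

\begin{proof}
Write $x_j=\sum_v t_{j,v}v$ as a convex combination. Call a coefficient floating if it lies in $(0,1)$, and suppose that there are $f>0$ of these. Call a coordinate large if the sum of its absolute values, over the vectors with floating coefficients, exceeds $2\kappa$. There are fewer than $f/2$ large coordinates, and at most $f/2$ indices $j$ with a floating coefficient. So we can move the floating coefficients, preserving each $\sum_v t_{j,v}$ and each large coordinate of $\sum_{j,v} t_{j,v}v$, until one more reaches $0$ or $1$. Repeat this until none is floating. A coordinate changes only after it ceases to be large, and then by at most $2\kappa$ in total.
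\end{proof}

\subsection{The slits and the fixed tiles}
The polygons, with a band across each entry, form a ribbon graph with ports. Draw the wires and hubs of Theorem \ref{wires} in it. Every vertex of the decomposition is the initial point of a wire.

These wires will be our slits. For the moment we let several doors share an endpoint at a vertex. At the end of \S\ref{verts}, one of the corners at each vertex will be given weight $0$. We then prolong the wire a little into that corner, and separate the endpoints of the doors along the two banks of the prolongation.

An entry crossed by a wire becomes two doors, and every other edge becomes one door. Cut each polygon along its strands, and regard each resulting arc of wire as a single \emph{wire corner}. A strand which crosses its polygon gives two wire corners, and a strand which ends inside gives one. A port is counted as part of its strand. All the other corners are \emph{ordinary}. By Lemma \ref{marks}(iv), each wire corner has a private run of $r$ ordinary corners on either side.

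Replace each hub by the inscribed polygon on the wire corners that it touches. Omitting some of these corners if necessary, identify it with the relay polygon or the absorbing polygon. For a relay, the distinguished corner is the end of its own wire, and that wire ends in the tile $E$ of the relay. Also, for each candidate, cut off a \emph{candidate polygon} on $44$ consecutive corners beginning with the candidate. The tilings of all these polygons will be chosen later. We now tile everything else.

After the hubs are removed, a wire corner has a private run on one side. On the other side it has another private run, or it is joined to a second wire corner by an edge of a hub. Using diagonals from the wire corner to a private run, we can cut off a fan of up to $C_0+10$ triangles, with one copy of $E$ at any place in the fan if desired. We use such a copy for each endpoint of a wire that is neither at a port nor at the wire's own relay. We then cut off what is left of the wire corner by one triangle. In the case of two wire corners joined by an edge, we cut off both by two triangles.

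Every strand $s$ has such a fan on each of its banks. So the contribution $e_s$ of these tiles to the discrepancy can be made any even integer with $|e_s|\leq C_0+2$. Let $h_s$ be the expected contribution of the hub polygon at $s$ in its reference state, with $h_s=0$ if there is none. At the distinguished corner of a relay we have $h_s=Bc-Bc=0$, and in all cases $|h_s|\leq C_0$. Choosing the $e_s$ successively along each wire $w$, we arrange that $e_s=0$ whenever $h_s=0$, and that
\begin{equation}\label{ref}
\Big|\sum_{s\subset w}(e_s+h_s)\Big|\leq1.
\end{equation}

The remaining polygons have only ordinary corners, and at least $r$ of them. Triangulate them in zigzag fashion, so that each corner meets at most three triangles. Every ordinary corner has now been divided among an absolutely bounded number of tiles and candidate polygons, and it meets no hub.

\subsection{The discrepancy at the vertices}\label{verts}
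Fix a triangulation of each candidate polygon. Each vertex $v$ must select one of its candidates. In the selected polygon, the triangulation is replaced by $E$, with weight $0$ at the candidate.

List the corners of tiles and candidate polygons that lie in ordinary corners at $v$, in cyclic order starting from the port. Those before the selected candidate will lie on one bank of the slit, and those after it on the other. Let $\sigma_x$ be $1$, $0$ or $-1$ according as the corner $x$ comes before, at or after the selected candidate. Up to sign, the contribution of $v$ to the discrepancy is
\[ \beta_v=\sum_{x\text{ at }v}\sigma_x\,\omega_x, \]
where $\omega_x$ is the weight of $x$. These weights also depend on the selections made by other vertices.

\begin{lemma}\label{tips}
The selections can be made so that $|\beta_v|\leq B_0$ for every $v$, where $B_0$ is an absolute constant.
\end{lemma}

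\begin{proof}
Number the candidates at $v$ from $1$ to $n_v$. A real number $t_v\in[1,n_v]$ determines a random selection with mean $t_v$, supported on $\lfloor t_v\rfloor$ and $\lceil t_v\rceil$. Write $t=(t_v)$, and let $\bar\sigma_x(t_v)$ and $\bar\omega_x(t)$ be the resulting expectations. The function
\[ \bar\beta_v(t)=\sum_{x\text{ at }v}\bar\sigma_x(t_v)\,\bar\omega_x(t) \]
is continuous. When $t_v=1$, the weight before the selected candidate is absolutely bounded by Lemma \ref{marks}(iii), while the weight after it is at least $2(A'-4G-2)$. So $\bar\beta_v<0$ there if $A'$ is large. Similarly $\bar\beta_v>0$ when $t_v=n_v$. By the Poincar\'e--Miranda form of Brouwer's theorem, all the $\bar\beta_v$ vanish at some point $t^*$.

Freeze the coefficients $\bar\sigma_x(t^*_v)$, and consider the vector with coordinates $\sum_{x\text{ at }v}\bar\sigma_x(t_v^*)\omega_x$. Selecting a candidate changes $44$ weights, each by an absolutely bounded amount. It therefore adds to this vector a vector of absolutely bounded $\ell^1$ norm. By Lemma \ref{round}, we can select $\lfloor t_v^*\rfloor$ or $\lceil t_v^*\rceil$ at each $v$ so that all coordinates are absolutely bounded.

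Finally, $\sigma_x$ differs from $\bar\sigma_x(t^*_v)$ only at or between these two candidates. By Lemma \ref{marks}(iii) this changes the sum by an absolutely bounded amount.
\end{proof}

Make these selections, and prolong the wires as described above. Any choice of tilings for the hubs now gives a slit tiling of $X$.

\subsection{Proof of Theorem \ref{exist}}
Take
\begin{equation}\label{defB}
B=\lceil B_0\rceil+1+2C_0.
\end{equation}
The discrepancy of a slit $w$ is the sum of four terms:
\begin{itemize}
\item the contribution of its vertex, if it has one, which is at most $B_0$ in absolute value;
\item the sum in \eqref{ref};
\item the deviation $\eta_w$ from the reference expectation caused by the relays of other wires;
\item the deviation $\gamma_w$ from the reference value caused by its own hub.
\end{itemize}
The reference contribution of the hub of $w$ is an integer, so the sum of the first three terms is an integer.

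We can give $\gamma_w$ any integer value in $[-B,B]$. For an absorber, all the corners lie on the same bank of $w$, and we switch the tilings of $|\gamma_w|$ copies of $P'$. This affects no other slit. For a relay, we use $\tau_1$ in place of $\tau_0$ in $|\gamma_w|$ copies of $P$, on the appropriate side of $E$. By Lemma \ref{mean}, every outcome of these random tilings gives the required $\gamma_w$, and the expected contributions to the other slits are unchanged. By \eqref{defB}, we can thus balance $w$ as soon as $\eta_w$ is known and $|\eta_w|\leq2C_0$.

We determine the $\eta_w$ by induction on the generation. In generation $0$ they vanish. Suppose that they are known, and at most $2C_0$ in absolute value, for all generations before $k$. Consider the relays whose non-distinguished corners lie on wires of generation $k$. They belong to wires of earlier generations, so we know which random tiling is needed in each of their copies of $P$.

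Each outcome in such a copy contributes a vector of discrepancies, indexed by the wires of generation $k$, of $\ell^1$ norm at most $C_0$. Its mean is the same as in the reference state. Apply Lemma \ref{round} to all these copies at once. We obtain tilings for which $|\eta_w|\leq2C_0$ for every $w$ of generation $k$. This completes the induction, and the resulting slit tiling is balanced.

It remains to check boundedness. The polygons of Lemma \ref{marks} have boundedly many sides, and the vertices have bounded degree. Each edge is crossed by at most one wire. So there are boundedly many patterns of strands and doors in a polygon or near a vertex, and all of them can be drawn in a bounded subdivision. This gives the required triangulation.

A strand which is not a corner of a hub polygon contributes $e_s=0$ to the discrepancy. By Theorem \ref{wires}, a slit has at most $N+K$ other strands. Each strand, and the prolongation at a vertex, carries bounded total weight. Hence every subarc of a slit has bounded discrepancy. All these bounds depend only on $\epsilon$. \qed

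\end{document}
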